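# The Heat Kernel at Complex Times and Spectral Multipliers on Stratified Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate how the heat kernel $p_{1+i\tau}$ of an arbitrary stratified group spreads as $\tau\to\infty$. As an application, we show that the multiplier theorem of Christ and Mauceri–Meda is never sharp on a non-abelian stratified group. The condition $s>Q/2$ can always be replaced by $s>(Q-1)/2$, and by $s>(Q-4)/2$ if the last layer has dimension at least four. We reach the optimal condition, half the topological dimension, on all groups of step two whose second layer has dimension at most four, and on the model filiform groups of every step.

## 1. Introduction

On H-type groups, the behaviour of the heat kernel at infinity is known in great detail. Continuing a line of work that goes back to Gaveau, Bruno and Calzi [3] found asymptotic expansions for the kernel and all its radial derivatives. They start from the explicit Fourier transform of the kernel along the centre, whose poles determine the decay in the central directions. No such formula is available on a general stratified group. For real times, Baudoin and Yang [1] have recently controlled the first logarithmic derivatives of the heat kernel without it. For complex times, which govern the functional calculus of the sub-Laplacian, the $L^1$ bounds known in full generality still rest on the volume of balls. In this paper we prove a substitute for the explicit formula, valid in every step, and use it to improve the general multiplier theorem.

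Let $G$ be a stratified group of step $r\ge2$, topological dimension $d$ and homogeneous dimension $Q$, and let $\mathcal L$ be a sub-Laplacian on $G$. Fix a non-zero $\eta\in C_c^\infty((0,\infty))$, and let $\varsigma(\mathcal L)$ be the infimum of the $s$ such that
$$
\|F(\mathcal L)\|_{L^1\to L^{1,\infty}}\le C\sup_{\sigma>0}\|F(\sigma\,\cdot)\eta\|_{L^2_s}
$$
for all bounded Borel functions $F$. Here $L^2_s$ is the Sobolev space of order $s$ on $\mathbb R$.

Christ [4] and Mauceri and Meda [18] proved that $\varsigma(\mathcal L)\le Q/2$. Müller and Stein [19] and Hebisch [9] then discovered that $\varsigma(\mathcal L)=d/2$ on Heisenberg and related groups. The same equality holds on several other groups of step two [14, 15], including those with $d\le7$ or with second layer of dimension at most two. Martini and Müller [16] showed that $d/2\le\varsigma(\mathcal L)<Q/2$ in step two, and asked whether this remains true in higher step. The lower bound was settled in [17]. As far as we know, the upper bound has been obtained only on particular groups [10, 13]; the sharp theorem on the Engel group is a recent result of Han and Yang [8].

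Let $m$ be the dimension of the last layer $\mathfrak g_r$. Extend each $\lambda\in\mathfrak g_r^*$ by zero to the other layers, and define
$$
B_\lambda(Y,Z)=\lambda([Y,Z]),\qquad R=\min_{\lambda\ne0}\operatorname{rank}B_\lambda,\qquad \kappa=\min\{m,R+2\}.\tag{1.1}
$$
For $\lambda\neq0$ the form $B_\lambda$ is skew-symmetric and non-zero. Hence $R\ge2$ and $\kappa\ge\min\{m,4\}$. Our main result, Theorem 5.1, is that
$$
\varsigma(\mathcal L)\le\frac{Q-\kappa}{2}\qquad\text{for every }G\text{ and every }\mathcal L .
$$
In particular $\varsigma(\mathcal L)\le(Q-1)/2$, which answers the question of Martini and Müller. No better bound depending only on $Q$ is possible, since $d=Q-1$ when $\dim[\mathfrak g,\mathfrak g]=1$.

In step two we obtain $\varsigma(\mathcal L)=d/2$ whenever $m\le R+2$. This covers all groups with $m\le4$, and hence all those with $d\le8$. We also prove that $\varsigma(\mathcal L)=d/2$ whenever $\mathfrak g$ has an abelian subalgebra of codimension one, which extends [8] to every step. The exact threshold in the remaining cases is not determined here.

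The paper has five sections. Section 2 contains the notation, the basic estimates for the heat kernel, and two tools from real analytic geometry. Section 3 treats the groups with an abelian hyperplane, where the scheme of the proof appears in its simplest form. Section 4 treats arbitrary stratified groups. In Section 5 we deduce the multiplier theorem and some of its consequences.

Several of our ideas have antecedents. Weights coming from the difference between left- and right-invariant vector fields appear in [10, 13]. Decomposing the central frequency and differentiating with respect to it is the strategy of [14, 15, 16], where it is carried out with Laguerre expansions. We replace these expansions by an almost conserved operator, which is in the spirit of Moser's deformation argument. A geometric counterpart of the resulting concentration is the degeneration of blow-downs of geodesics [7]. Finally, Lemma 4.6 is a quantitative Sard lemma of the kind studied in [20].

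## 2. Preliminaries

### 2.1. Stratified Groups

Let $G$ be a simply connected Lie group with Lie algebra $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_r$, where $[\mathfrak g_1,\mathfrak g_j]=\mathfrak g_{j+1}$, $\mathfrak g_r\ne0=\mathfrak g_{r+1}$ and $r\ge2$. Then $Q=\sum_j j\dim\mathfrak g_j$, and the dilation $\delta_\sigma$ acts on $\mathfrak g_j$ as $\sigma^j$. We identify $Y\in\mathfrak g$ with a left-invariant vector field, and write $\tilde Y$ for the right-invariant one. A sub-Laplacian is $\mathcal L=-\sum X_l^2$, where $(X_l)$ is a basis of $\mathfrak g_1$. We fix an inner product for which this basis is orthonormal and the layers are orthogonal. Degrees of polynomials always refer to the dilations.

**Definition 2.1.** We denote by $\mathcal D^k$ the span of the operators $qD\tilde D$, where $q$ is a polynomial of degree at most $k$, and $D$ and $\tilde D$ are left- and right-invariant differential operators, respectively, of any order.

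Invariant vector fields lower degrees. Therefore $\mathcal D^k\mathcal D^l\subseteq\mathcal D^{k+l}$, each $\mathcal D^k$ is closed under formal adjoints, and $[q,\mathcal D^k]\subseteq\mathcal D^{k+\deg q-1}$.

Let $\mathfrak a$ be a dilation-invariant abelian ideal, and let $\mathfrak v=\mathfrak a^\perp$. We use the coordinates $(x,t)\mapsto\exp t\,\exp x$, with $x\in\mathfrak v$ and $t\in\mathfrak a$, in which Haar measure is Lebesgue measure. We set $|g|_G=\max_j|g_j|^{1/j}$, where $g_j$ is the component of $x+t$ in $\mathfrak g_j$. For $\lambda\in\mathfrak a^*$, let $\delta_\sigma\lambda=\lambda\circ\delta_\sigma$ and
$$
f^\lambda(x)=\int_{\mathfrak a}f(x,t)e^{-i\lambda\cdot t}\,dt .
$$
The symbol $\|\cdot\|$ without a subscript is the norm of $L^2(\mathfrak v)$. A right translation acts on $f^\lambda$ by a measure-preserving change of variables and a unimodular factor. Hence
$$
\|(f*k)^\lambda\|\le\|f^\lambda\|\,\|k\|_1.\tag{2.1}
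$$

Let $\mathcal D_0^k$ consist of the elements of $\mathcal D^k$ that commute with translations in $t$. The left-invariant operators and the derivatives $\partial_t$ belong to $\mathcal D_0^0$. Each $P\in\mathcal D_0^k$ induces operators $P^\lambda$ on $\mathcal S(\mathfrak v)$, with $(Pf)^\lambda=P^\lambda f^\lambda$ and $(P^*)^\lambda=(P^\lambda)^*$. In particular $\mathcal L^\lambda$ is symmetric and non-negative. Thus, for $u\in C^1(\mathbb R;\mathcal S(\mathfrak v))$,
$$
\sup_{|\tau|\le T}\|u(\tau)\|\le\|u(0)\|+T\sup_{|\tau|\le T}\|(\partial_\tau+i\mathcal L^\lambda)u(\tau)\|.\tag{2.2}
$$

From now on $T\ge2$ and $|\tau|\le T$. The constants implicit in $\lesssim$ may depend on the group, on fixed operators and exponents, and on the orders of derivatives. They never depend on $T$, $\tau$ or $\lambda$. We write $A\lessapprox B$ if $A\lesssim T^\varepsilon B$ for every $\varepsilon>0$. A quantity is *negligible* if it is $O(T^{-N})$ for every $N$.

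### 2.2. The Heat Kernel

Write $F(\mathcal L)f=f*K_F$, and let $p_z$ be the kernel of $e^{-z\mathcal L}$, for $\operatorname{Re}z>0$. By Hulanicki's theorem [12], the map $F\mapsto K_F$ is continuous from $\mathcal S(\mathbb R)$ to $\mathcal S(G)$. Hence $z\mapsto p_z$ is holomorphic with values in $\mathcal S(G)$.

**Lemma 2.2.** *If $P\in\mathcal D^k$, $a>0$ and $N\in\mathbb N$, then $\|(Pp_{a+i\tau})^\lambda\|\lesssim T^k(1+|\lambda|)^{-N}$.*

*Proof.* Since $\partial_t\in\mathcal D^0$, we may take $N=0$. Let $P=qD\tilde D$, and argue by induction on $k$. If $D=1$, then $u=(Pp_{a+i\tau})^\lambda$ satisfies
$$
(\partial_\tau+i\mathcal L^\lambda)u=i([\mathcal L,q]\tilde Dp_{a+i\tau})^\lambda .
$$
The operator $[\mathcal L,q]\tilde D$ lies in $\mathcal D^{k-1}$, and vanishes if $k=0$. So (2.2) gives the estimate.

In general, write $q(gg')=\sum q_l(g)q_l'(g')$, with $\deg q_l\le k$. Then
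$$
qD\tilde Dp_{a+i\tau}=\sum_l(q_l\tilde Dp_{a/2+i\tau})*(q_l'Dp_{a/2}),
$$
and (2.1) reduces the claim to the first case. ∎

**Lemma 2.3.** *Let $u=\sum b_l(P_lp_{1+i\tau})^\lambda$, where the $P_l$ are finitely many fixed elements of some $\mathcal D^{k_0}$ and the $b_l$ are bounded scalars. If $P\in\mathcal D_0^k$, then*
$$
\|P^\lambda u\|\lessapprox T^k(1+\|u\|).
$$

*Proof.* The operator $H=(P^*P)^\lambda$ is symmetric, so the sequence $\|H^ju\|$ is log-convex. By Lemma 2.2, for every $N\ge1$,
$$
\|P^\lambda u\|^2\le\|u\|\,\|Hu\|\le\|u\|^{2-1/N}\|H^Nu\|^{1/N}\lesssim(1+\|u\|)^2\,T^{2k+k_0/N}.\qquad∎
$$

We shall estimate the following time averages of the heat kernel.

**Definition 2.4.** We denote by $\mathcal K_T$ the set of the functions
$$
K=\int h'(\tau)\,p_{1+i\tau}\,d\tau,\qquad h\in C_c^\infty((-T,T)),\quad\|h\|_2+\|h'\|_2\le1 .
$$

Such a $K$ is the kernel of the multiplier $i\xi e^{-\xi}\hat h(\xi)$, where $\hat h(\xi)=\int h(\tau)e^{-i\tau\xi}d\tau$. Since $\|h'\|_1\lesssim T^{1/2}$, any norm bound for $p_{1+i\tau}$ passes to $K$ with an extra factor $T^{1/2}$. All estimates below are uniform in $K\in\mathcal K_T$.

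**Lemma 2.5.** *Let $K\in\mathcal K_T$ and $\varepsilon>0$. Put $S=T^{1+\varepsilon}$ and $\mathcal B=\{|g|_G\le S\}$.*

1. *For every $\gamma\ge0$, the integral $\int_{G\setminus\mathcal B}|K(g)|\,|g|_G^\gamma\,dg$ is negligible.*
2. *Let $E,E^*\subseteq\mathfrak a^*$ be Borel sets such that $\delta_\sigma E\subseteq E^*$ for $1/2\le\sigma\le1$. Then, for every $N$,*
$$
\int_E\|K^\lambda\|^2\,d\lambda\lesssim\int_{E^*}(1+|\lambda|)^{-N}\,d\lambda .
$$

*Proof.* **1.** Lemma 2.2 and Plancherel's theorem give $\||\cdot|_G^NK\|_2\lesssim T^{N+1/2}$ when $N$ is a multiple of $r!$. For large $N$, the Cauchy–Schwarz inequality bounds the integral by a multiple of $T^{N+1/2}S^{Q/2+\gamma-N}$.

**2.** For $\sigma\in[1,2]$ let
$$
K_\sigma=\sigma^{-Q}K\circ\delta_{1/\sigma}=\int h'(\tau)p_{\sigma^2(1+i\tau)}\,d\tau .
$$
Then $\|K_\sigma^\lambda\|\asymp\|K^{\delta_\sigma\lambda}\|$. Take the Friedrichs extension of $\mathcal L^\lambda$. Uniqueness for the Cauchy problem gives $p^\lambda_{z+1/2}=e^{-z\mathcal L^\lambda}p^\lambda_{1/2}$ for $\operatorname{Re}z\ge0$, so that
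$$
K_\sigma^\lambda=F_\sigma(\mathcal L^\lambda)p_{1/2}^\lambda,\qquad F_\sigma(\xi)=i\sigma^2\xi e^{(1/2-\sigma^2)\xi}\,\hat h(\sigma^2\xi).
$$
For $\xi\ge0$ we have $\int_1^2|F_\sigma(\xi)|^2d\sigma\lesssim\xi e^{-\xi}\|\hat h\|_2^2\lesssim1$. The spectral theorem and Lemma 2.2 therefore give
$$
\int_1^2\|K^{\delta_\sigma\lambda}\|^2d\sigma\lesssim\|p_{1/2}^\lambda\|^2\lesssim(1+|\lambda|)^{-N}.
$$
For each $\sigma\in[1,2]$, a change of variables gives $\int_E\|K^\lambda\|^2d\lambda\lesssim\int_{E^*}\|K^{\delta_\sigma\lambda}\|^2d\lambda$. It remains to integrate in $\sigma$. ∎

### 2.3. Two Tools from Real Analytic Geometry

The first tool is Hironaka's principalization theorem [11]; see [2, Theorem 1.10], applied to the product of the ideals.

**Theorem 2.6.** *Let $M$ be a compact real analytic manifold. Let $\mathcal I_1,\dots,\mathcal I_k$ be ideal sheaves, each generated by finitely many analytic functions and non-zero on every component of $M$. Then there are a compact real analytic manifold $\tilde M$ and an analytic map $\pi\colon\tilde M\to M$ such that:*

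1. *$\pi$ is a diffeomorphism between open subsets of full measure;*
2. *every point of $\tilde M$ is the origin of a coordinate system in which each $\pi^*\mathcal I_j$ is generated by a monomial, and the Jacobian of $\pi$ is a monomial times a non-vanishing function.*

The second tool is the o-minimality of the globally subanalytic sets, which we call *definable*. They form the smallest class that contains the graphs of polynomials and of analytic functions restricted to compact cubes, and is closed under Boolean operations, products and projections. A map is definable if its graph is. We use three facts from [6, Section 4]:

- every definable surjection has a definable section;
- a definable map on $U\subseteq\mathbb R^d$ is $C^2$ on an open subset of $\mathbb R^d$ of full measure in $U$;
- the members of a definable family of sets have a bounded number of connected components.

Suppose that $f\colon U\to\mathbb R^d$, with $U\subseteq\mathbb R^d$, runs through a uniformly bounded definable family. Regular points are isolated in their fibres, so the last fact and the area formula give
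$$
\int_U|df_1\wedge\dots\wedge df_d|\lesssim1.\tag{2.3}
$$

## 3. Groups with an Abelian Hyperplane

In this section $\mathfrak a$ is an abelian subalgebra of codimension one. Since $\mathfrak g$ is nilpotent, $\mathfrak a$ contains $[\mathfrak g,\mathfrak g]$, and so it is a dilation-invariant ideal. The main examples are the model filiform groups, whose only non-trivial brackets are $[Y_0,Y_j]=Y_{j+1}$ for $1\le j<r$. The case $r=3$ is the Engel group.

**Theorem 3.1.** *If $K\in\mathcal K_T$, then $\|K\|_1\lessapprox T^{d/2}$.*

After an orthogonal change of basis, $\mathfrak v=\mathbb RX_1$ and $X_l\in\mathfrak a$ for $l\ge2$. Then
$$
\mathcal L^\lambda=-\partial_x^2+V_\lambda(x),\qquad V_\lambda(x)=\sum_{l\ge2}\lambda\big(e^{x\operatorname{ad}X_1}X_l\big)^2 .
$$
Choose homogeneous linear coordinates $t_j$ on $\mathfrak a$, of degrees $w_j$, and let $\lambda_j$ be the dual coordinates. Notice that $\sum(w_j-1)=Q-d$. The next lemma uses the fact that the solution cannot cross a high potential barrier in polynomial time.

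**Lemma 3.2.** *Let $0<\theta\le1$, and suppose that $|\lambda_k|\ge\theta^{w_k-1}$ for some $k$ with $w_k\ge2$. Then, for all $j$, $N$ and $N'$, uniformly in $\theta$,*
$$
\|\partial_{\lambda_j}^Np_{1+i\tau}^\lambda\|\lessapprox(T\theta^{1-w_j})^N(1+|\lambda|)^{-N'} .
$$

*Proof.* Lemma 2.3, applied to powers of $1-\Delta_t$, reduces the claim to $N'=0$. Fix $\varepsilon>0$ and put $L=T^\varepsilon/\theta$.

The vectors $(\operatorname{ad}X_1)^kX_l$, with $k\ge0$ and $l\ge2$, span $\mathfrak a$. Hence $\max_{[1,2]}V_\lambda^{1/2}$ is a norm in $\lambda$. By scaling,
$$
\max_{[L,2L]}V_\lambda^{1/2}\asymp\max_kL^{w_k-1}|\lambda_k|\ge T^\varepsilon ,
$$
and the same holds on $[-2L,-L]$. By Markov's inequality for polynomials, each of these intervals has a subinterval of length $\gtrsim L$ on which $V_\lambda\gtrsim T^{2\varepsilon}$. Choose a smooth $\chi\colon\mathbb R\to[0,1]$ which vanishes on $[-L,L]$ and equals $1$ outside $[-2L,2L]$, with $\chi'$ supported in these subintervals and $|\chi'|+|\chi''|\lesssim1$.

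Write $w=w_j$ and $u_N=\partial_{\lambda_j}^Np^\lambda_{1+i\tau}$, and let a dot denote $\partial_{\lambda_j}$. Then
$$
(\partial_\tau+i\mathcal L^\lambda)u_N=-iN\dot Vu_{N-1}-i\tbinom N2\ddot Vu_{N-2}.\tag{3.1}
$$
Here $\dot V=x^{w-1}Y^\lambda$ for a fixed complex linear combination $Y$ of the $X_l$, $l\ge2$, and $\ddot V$ is a constant multiple of $x^{2w-2}$.

We claim that $\|\chi u_N\|$ is negligible. At $\tau=0$ this holds because $p_1$ is a Schwartz function and $L\ge T^\varepsilon$. Since $V_\lambda=(\mathcal L+X_1^2)^\lambda$, Lemma 2.2 gives, for every $k$,
$$
\|[\mathcal L^\lambda,\chi]u_N\|\lesssim T^{-2k\varepsilon}\big(\|V_\lambda^ku_N\|+\|V_\lambda^k\partial_xu_N\|\big)\lesssim T^{Nw-2k\varepsilon}.
$$
Moreover $\|\chi\dot Vu_{N-1}\|^2\le\|\chi u_{N-1}\|\,\|\dot V^2u_{N-1}\|$. This is negligible by induction on $N$ and Lemma 2.2, and the term with $\ddot V$ is treated likewise. Applying (2.2) to $\chi u_N$ proves the claim.

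Up to negligible errors, we may thus bound $|x|$ by $2L$ on the right-hand side of (3.1). Let $M_N=1+\sup_\tau\|u_N\|$, and $M_{-1}=0$. Then $M_0\lesssim1$, while (2.2) and Lemma 2.3 give
$$
M_N\lesssim T^{1+\varepsilon}L^{w-1}M_{N-1}+TL^{2w-2}M_{N-2}.
$$
Hence $M_N\lesssim(T^{1+\varepsilon}L^{w-1})^N$. As $\varepsilon$ is arbitrary, the lemma follows. ∎

*Proof of Theorem 3.1.* Fix $\varepsilon>0$, and let $S$ and $\mathcal B$ be as in Lemma 2.5. It is enough to estimate $\int_{\mathcal B}|K|$. Take $\beta\in C_c^\infty((-2,2))$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$, and set
$$
\beta_\theta(\lambda)=\prod_{w_j\ge2}\beta(\theta^{1-w_j}\lambda_j).
$$
Let $\theta$ run through $1,1/2,\dots,\theta_*$, where $\theta_*\asymp1/T$. Put $\chi_1=1-\beta_1$, and $\chi_\theta=\beta_{2\theta}-\beta_\theta$ for $\theta<1$. Then $K=K_*+\sum K_{(\theta)}$, where $K_*^\lambda=\beta_{\theta_*}(\lambda)K^\lambda$ and $K_{(\theta)}^\lambda=\chi_\theta(\lambda)K^\lambda$. By Lemma 2.5,
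$$
\|K_*\|_2^2\lesssim T^{d-Q},\qquad\|K_{(\theta)}\|_2^2\lesssim\theta^{Q-d}.
$$
In particular $\int_{\mathcal B}|K_*|\lesssim T^{d/2+Q\varepsilon/2}$.

Lemma 3.2 applies on the support of $\chi_\theta$, and yields $\|t_j^NK_{(\theta)}\|_2\lesssim T\,(T\theta^{1-w_j})^N$ for all $N$. So the $L^2$ norm of $K_{(\theta)}$ on $\{|t_j|>S\theta^{1-w_j}\}$ is negligible. The part of $\mathcal B$ outside all these sets has measure $\lesssim S^d\theta^{d-Q}$. Therefore $\int_{\mathcal B}|K_{(\theta)}|\lesssim S^{d/2}$. There are $O(\log T)$ values of $\theta$, and the theorem follows. ∎

## 4. General Stratified Groups

Now $G$ is arbitrary and $\mathfrak a=\mathfrak g_r$. Since $\mathfrak a$ is central, $(x,t)$ are exponential coordinates, and the right-invariant operators also belong to $\mathcal D_0^0$. Recall $B_\lambda$, $R$ and $\kappa$ from (1.1), and define $J_\lambda$ on $\mathfrak v$ by $(J_\lambda Y,Z)=B_\lambda(Y,Z)$.

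**Theorem 4.1.** *If $K\in\mathcal K_T$, then $\|K\|_1\lessapprox T^{(Q-\kappa)/2}$.*

The proof has three ingredients. We first split $\mathfrak a^*$ into cells on which $B_\lambda$ varies by controlled changes of basis. We then show that, on each cell, a derivative of $p^\lambda_{1+i\tau}$ costs $T^{r-1}$ instead of $T^r$. This confines the corresponding part of $K$ to a set whose volume we can estimate.

### 4.1. Decomposition into Cells

Let $n=m-1$ and $I=[1/2,2]^m$, with variable $y=(y_0,\dots,y_n)$.

**Lemma 4.2.** *There are finitely many $\mathbb R^n$-valued maps $\psi$, analytic near $[-2,2]^n$, each with a choice of orthonormal coordinates on $\mathfrak a^*$, such that the maps*
$$
\Psi(y)=\rho\,y_0\,\big(1,\psi(c_1y_1,\dots,c_ny_n)\big),\qquad y\in I,\quad\rho\in2^{\mathbb Z},\quad c_j\in\{\pm1,\pm\tfrac12,\pm\tfrac14,\dots\},
$$
*which we call* cells, *have the following properties, with constants independent of the cell.*

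1. *There are functions $\chi_\Psi\ge0$, vanishing outside $\Psi(I)$, with $\sum\chi_\Psi=1$ almost everywhere. They satisfy $\int f\chi_\Psi\,d\lambda=\int_If(\Psi(y))b_\Psi(y)\,dy$ for all locally integrable $f$, where $b_\Psi$ is smooth, is supported in the interior of $I$, and obeys $|\partial^\alpha b_\Psi|\lesssim\rho^m$.*
2. *On $I$, $|\det\Psi'|$ is comparable to a constant $\mathcal J_\Psi\lesssim\rho^m|c_1\cdots c_n|$.*
3. *There are layer-preserving endomorphisms $A_j(y)$ of $\mathfrak v$, bounded with all their derivatives, such that*
$$
B_{\partial_j\Psi}(Y,Z)=B_\Psi(A_jY,Z)+B_\Psi(Y,A_jZ),\qquad j=0,\dots,n.\tag{4.1}
$$
4. *For each $\psi$, some $R\times R$ minor of $J_{(1,\mu)}$ does not vanish for any $\mu\in\psi([-2,2]^n)$.*

*Proof.* If $m=1$, take the cells $\pm\rho y_0$. Otherwise, apply Theorem 2.6 to the unit sphere of $\mathfrak a^*$ and to those ideals $\mathcal I_k(J)$, generated by the $k\times k$ minors of $J_\lambda$, which are non-zero. Near a point of $\tilde M$, and after a rotation of $\mathfrak a^*$, the vector $\pi(z)$ is a positive multiple of $(1,\psi(z))$. Write $J=J_{(1,\psi(z))}$, and work in the local ring of analytic germs at $z=0$.

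The ideal $\mathcal I_1(J)$ is principal, so it is generated by an entry $f$ of $J$. Row and column operations bring $J$ to the form $\operatorname{diag}(f,J')$, where $f$ divides every entry of $J'$. Then $\mathcal I_k(J)=f\,\mathcal I_{k-1}(J')$, and we may iterate. We obtain
$$
J=M_1\Delta M_2,
$$
where $M_1$ and $M_2$ are analytic and invertible, and $\Delta$ is diagonal with entries that are monomials or zero. Now $z_j\partial_{z_j}\Delta$ is $\Delta$ times a constant diagonal matrix. Hence
$$
z_j\partial_{z_j}J=A'J+JA''
$$
with $A'$ and $A''$ analytic. Taking skew-symmetric parts, we get $z_j\partial_{z_j}J=JA+A^{\top}J$, where $A=(A''+A'^{\top})/2$. The forms $B_\lambda$ pair $\mathfrak g_k$ only with $\mathfrak g_{r-k}$. So this identity remains true when $A$ is replaced by its block-diagonal part with respect to the layers.

Rescale the coordinates so that all this holds near $[-2,2]^n$. We may also arrange that 4 holds, because $J$ has rank at least $R$ at $z=0$. Property 3 follows with $A_j(y)=A(c_1y_1,\dots,c_ny_n)/y_j$ for $j\ge1$, and $A_0=\mathrm{Id}/(2y_0)$. Property 2 holds because $\det\psi'$ is a monomial times a non-vanishing function.

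Finally, take a finite smooth partition of unity on $\tilde M$ subordinate to the cubes $(-1,1)^n$ of such charts. Multiply it by smooth dyadic partitions in each variable $z_j$ and in the radial variable. Since $\pi$ is a diffeomorphism outside null sets, a change of variables gives 1. ∎

### 4.2. Regularity in the Central Frequency

**Proposition 4.3.** *For every multi-index $\alpha$, uniformly over the cells and over $y\in I$,*
$$
\|\partial_y^\alpha\,p_{1+i\tau}^{\Psi(y)}\|\lessapprox T^{(r-1)|\alpha|}.
$$

On an H-type group, $p^\lambda_{1+i\tau}$ has poles at $|\lambda|=i\pi k/(1+i\tau)$. For large $\tau$, their distance from the real axis is comparable to their modulus divided by $|\tau|$. This is the scale of regularity that the proposition gives when $r=2$.

We prepare the proof with two algebraic lemmata. A polynomial map $\phi\colon\mathfrak v\to\mathfrak g$ has *type $j$* if its component in $\mathfrak g_l$ is homogeneous of degree $l-j$ for every $l$. Thus $x$ has type $0$, a constant in $\mathfrak g_j$ has type $j$, and types add under brackets. If $\phi$ has type $j$, then $B_\lambda(x,\phi(x))$ has degree $r-j$ in $x$. The first lemma says that it acts as if it had one degree less.

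**Lemma 4.4.** *Let $\phi$ have type $j$, where $0\le j<r$. Then multiplication by $B_\lambda(x,\phi(x))$ equals $P^\lambda$ for some $P\in\mathcal D_0^{r-j-1}$.*

*Proof.* Let $(Y_k)$ be a basis of $\mathfrak g$ with $Y_k\in\mathfrak g_{w_k}$. By expanding $\phi$ in this basis, we reduce to the case of a constant $\phi=Y\in\mathfrak g_j$, with $1\le j<r$. We use downward induction on $j$.

Write $e^{\operatorname{ad}x}Y=\sum q_k(x)Y_k$, so that $q_k$ is homogeneous of degree $w_k-j$. As vector fields, $Y=\sum q_k\tilde Y_k$. Hence
$$
\sum_{w_k=r}q_k\tilde Y_k=Y-\sum_{w_k<r}q_k\tilde Y_k\in\mathcal D_0^{r-j-1}.
$$
The left-hand side acts on $f^\lambda$ as multiplication by $i\lambda(e^{\operatorname{ad}x}Y)$, and
$$
\lambda(e^{\operatorname{ad}x}Y)=B_\lambda(x,Y)+B_\lambda\Big(x,\sum_{k\ge1}\frac{(\operatorname{ad}x)^kY}{(k+1)!}\Big).
$$
The last term is a combination of the $B_\lambda(x,Y_k)$ with $j<w_k<r$, with coefficients of degree $w_k-j$. It is therefore covered by the inductive hypothesis. ∎

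For $X\in\mathfrak g_1$, let $v(x)=\dfrac{\operatorname{ad}x}{1-e^{-\operatorname{ad}x}}X$. This is the vector field $X$ in exponential coordinates, so that
$$
X^\lambda=v_{\mathfrak v}(x)\cdot\nabla_x+i\lambda(v(x)).\tag{4.2}
$$
Endomorphisms of $\mathfrak v$ are extended by zero on $\mathfrak a$.

**Lemma 4.5.** *For each layer-preserving endomorphism $A$ of $\mathfrak v$ there are a map $\phi_A$ of type $0$ and, for each $X\in\mathfrak g_1$, a map $\phi_{A,X}$ of type $1$, all linear in $A$, with the following property. If $\lambda,\nu\in\mathfrak a^*$ satisfy $B_\nu=B_\lambda(A\,\cdot,\cdot)+B_\lambda(\cdot,A\,\cdot)$, then*
$$
\nu(v(x))+X\big[B_\lambda(x,\phi_A(x))\big]=B_\lambda(x,\phi_{A,X}(x)).
$$

*Proof.* Let $\Theta(z)=(e^z-1-z)/z^2$ and $\phi_A(x)=\Theta(\operatorname{ad}x)Ax$. We write $\equiv$ for equality modulo terms $B_\lambda(x,\phi(x))$, where $\phi$ has type $1$, is linear in $A$, and is independent of $\lambda$ and $\nu$.

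Since $(1-e^{-z})/z=1-z\Theta(-z)$, we have $X=v-[x,\Theta(-\operatorname{ad}x)v]$. Moreover $\nu(X)=0$, and $v$ has type $1$. Thus
$$
\nu(v)=B_\nu(x,\Theta(-\operatorname{ad}x)v)\equiv B_\lambda(Ax,\Theta(-\operatorname{ad}x)v).
$$
The Jacobi identity reads
$$
B_\lambda(Y,[x,Z])+B_\lambda([x,Y],Z)=B_\lambda(x,[Y,Z]).
$$
It allows us to move the powers of $\operatorname{ad}x$ to the first argument, and we get $\nu(v)\equiv B_\lambda(\phi_A,v)$. On the other hand,
$$
X\big[B_\lambda(x,\phi_A)\big]=B_\lambda(v,\phi_A)+B_\lambda(x,X\phi_A)\equiv-B_\lambda(\phi_A,v).
$$
Adding the two relations proves the lemma. ∎

*Proof of Proposition 4.3.* Let $\mathcal E^k$ be the space of finite sums $\sum b_l(y)P_l^{\Psi(y)}$, where the $P_l\in\mathcal D_0^k$ are fixed and the $b_l$ are bounded with all their derivatives, uniformly over the cells. Clearly $\mathcal E^k\mathcal E^l\subseteq\mathcal E^{k+l}$.

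Each component of $\partial_j\Psi$ is the product of such a function $b$ and of the first coordinate $\Psi_0=\rho y_0$. Multiplication by $\Psi_0$ is induced by $-i\partial_{t_0}\in\mathcal D_0^0$. Also $\partial_{\lambda_l}f^\lambda=-i(t_lf)^\lambda$ and $[t_l,\mathcal D_0^k]\subseteq\mathcal D_0^{k+r-1}$. It follows that
$$
[\partial_j,\mathcal E^k]\subseteq\mathcal E^{k+r-1}.\tag{4.3}
$$
It also follows that every $y$-derivative of $u=p_{1+i\tau}^{\Psi(y)}$ has the form required in Lemma 2.3.

Consider the operators
$$
W_j=i\partial_j+B_{\Psi(y)}\big(x,\phi_{A_j(y)}(x)\big).
$$
By (4.2), the commutator $[X^{\Psi},W_j]$ is multiplication by $(\partial_j\Psi)(v)+X[B_\Psi(x,\phi_{A_j})]$. In view of (4.1) and Lemma 4.5, this function equals $B_\Psi(x,\phi_{A_j,X})$. Lemma 4.4 then gives
$$
W_j-i\partial_j\in\mathcal E^{r-1},\qquad[\mathcal L^\Psi,W_j]\in\mathcal E^{r-2}.\tag{4.4}
$$

Let $|\alpha|=N\ge1$ and $W=W_0^{\alpha_0}\cdots W_n^{\alpha_n}$. Moving all derivatives to the right by means of (4.3) and (4.4), we find
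$$
W=i^N\partial^\alpha+\sum_{|\alpha'|<N}E_{\alpha'}\partial^{\alpha'},\qquad[\mathcal L^\Psi,W]=\sum_{|\alpha'|<N}E'_{\alpha'}\partial^{\alpha'},
$$
with $E_{\alpha'}\in\mathcal E^{(N-|\alpha'|)(r-1)}$ and $E'_{\alpha'}\in\mathcal E^{(N-|\alpha'|)(r-1)-1}$.

We have $(\partial_\tau+i\mathcal L^\Psi)Wu=i[\mathcal L^\Psi,W]u$, and $\|Wu\|\lesssim1$ at $\tau=0$. Fix $y$, and let $M_N$ be one plus the supremum of $\|\partial^\alpha u\|$ over $|\alpha|=N$ and $|\tau|\le T$. Applying (2.2) to $Wu$, and Lemma 2.3 to each lower-order term, we obtain
$$
M_N\lessapprox\sum_{k<N}T^{(N-k)(r-1)}M_k .
$$
Since $M_0\lesssim1$, the proposition follows by induction. ∎

### 4.3. A Volume Estimate

For a cell $\Psi$ and $\theta>0$, let $U(\Psi,\theta)$ be the compact set of the $(x,t)$ such that $|(x,t)|_G\le1$ and, for some $y\in I$,
$$
|J_{\Psi(y)}x|\le\theta,\qquad|\nabla_y(\Psi(y)\cdot t)|\le\theta.\tag{4.5}
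$$
For fixed $y$, these conditions include $R+1$ independent linear constraints. The next lemma shows that the resulting volume bound survives the union over $y$.

**Lemma 4.6.** *For the cells with $\rho=1$, we have $|U(\Psi,\theta)|\lesssim\theta^{R+1}$, uniformly in $\Psi$ and $\theta$.*

*Proof.* Fix $\psi$, and regard $c\in[-1,1]^n$ and $\theta$ as parameters. Choose $y=y(x,t)$ satisfying (4.5), definably in $(x,t,c,\theta)$. We work on an open set of full measure in $U(\Psi,\theta)$ where $y$ is $C^2$. Write $\Psi=y_0(1,\mu)$ and $t=(t_0,t')$.

Call a differential form *tame* if it is a sum of a bounded number of terms $f\,df_1\wedge\dots\wedge df_k$, where $f$ and the $f_l$ are bounded definable functions of $(x,t,c,\theta)$. By (2.3), it suffices to show that the volume form $dx\wedge dt_0\wedge dt'$ is $\theta^{R+1}$ times a tame form.

The second condition in (4.5) says that
$$
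t_0+\mu\cdot t'=\theta b_0,\qquad t'\cdot d\mu=\theta\sum_{j=1}^nb_j\,dy_j,
$$
where the $b_j$ are bounded and definable. Differentiating both identities, we get
$$
dt_0\wedge dt'=\theta\Big(db_0-\sum_{j=1}^nb_j\,dy_j\Big)\wedge dt',\qquad
\omega:=\sum_{j=1}^ndt_j\wedge d\mu_j=\theta\sum_{j=1}^ndb_j\wedge dy_j.\tag{4.6}
$$

Split $x=(x',x'')$, where $x''\in\mathbb R^R$ corresponds to the columns of the minor in Lemma 4.2(4). The first condition in (4.5) gives $x''=\Gamma(\mu)x'+\theta a$. Here $a$ is bounded and definable, and $\Gamma$ is a rational matrix function with no poles on $\psi([-2,2]^n)$. Hence
$$
dx=\sum_{H\subseteq\{1,\dots,n\},\ |H|\le R}\theta^{R-|H|}\,\zeta_H\wedge d\mu_H,\tag{4.7}
$$
where the $\zeta_H$ are tame and $d\mu_H=\bigwedge_{j\in H}d\mu_j$. Finally,
$$
d\mu_H\wedge dt'=\pm\frac1{|H|!}\,\omega^{|H|}\wedge\bigwedge_{1\le j\le n,\ j\notin H}dt_j,
$$
which is $\theta^{|H|}$ times a tame form, by the second identity in (4.6). Together with (4.7) and the first identity in (4.6), this proves the claim. ∎

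### 4.4. Completion of the Proof of Theorem 4.1

Fix $\varepsilon>0$, and let $S$ and $\mathcal B$ be as in Lemma 2.5. Again it is enough to estimate $\int_{\mathcal B}|K|$. Write $K=\sum K_\Psi$, where $K_\Psi^\lambda=\chi_\Psi(\lambda)K^\lambda$.

The dilations act on $\mathfrak a^*$ as scalars. So the union of the sets $\delta_\sigma\Psi(I)$, $1/2\le\sigma\le1$, has measure $\lesssim\mathcal J_\Psi$. By Lemma 2.5,
$$
\|K_\Psi\|_2^2\lesssim\mathcal J_\Psi(1+\rho)^{-N}\qquad\text{for every }N.\tag{4.8}
$$
Consider the cells with $\rho>T^\varepsilon$, or $\rho<S^{-Q}$, or $|c_j|<S^{-Q}$ for some $j$. By (4.8) and Lemma 4.2(2), the sum of their norms $\|K_\Psi\|_2$ is $O(S^{-Q/2})$. They therefore contribute $O(1)$ to $\int_{\mathcal B}|K|$. There remain $O((\log T)^m)$ cells. Fix one of them, and put $U=U(\Psi,1/T)$.

**1.** *The integral of $|K_\Psi|$ over $\mathcal B\setminus\delta_SU$ is negligible.*

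Fix $t$ with $|t|\le S^r$. Then
$$
K_\Psi(\cdot,t)=(2\pi)^{-m}\int_Ie^{i\Psi(y)\cdot t}K^{\Psi(y)}b_\Psi(y)\,dy .
$$
Put $z=S^{r-1}y$, and write the phase as $T^\varepsilon\varphi(z)$. We have
$$
\nabla\varphi=T\,\nabla_y\big(\Psi(y)\cdot S^{-r}t\big).
$$
The derivatives of $\varphi$ of order at least two are $O(T^{-\varepsilon}\rho S^{2-r})$. They are therefore bounded, since $\rho\le T^\varepsilon$ and $r\ge2$. By Proposition 4.3, every $z$-derivative of $K^\Psi b_\Psi$ has norm $O(T^{1+m\varepsilon})$ in $L^2(\mathfrak v)$.

Split the integral by means of the cut-off $\beta(2|\nabla\varphi|)$, with $\beta$ as in Section 3. All the $z$-derivatives of this cut-off are bounded. On the support of the complementary part $|\nabla\varphi|\ge1/2$, and $\nabla\varphi/|\nabla\varphi|^2$ is bounded with all its derivatives. Each integration by parts gains a factor $T^{-\varepsilon}$, so this part is negligible in $L^2(\mathfrak v)$.

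On the support of the other part $|\nabla\varphi|\le1$. If $(x,t)\in\mathcal B\setminus\delta_SU$, this forces $T|J_{\Psi(y)}\delta_{1/S}x|>1$. At such a point, the other part is thus bounded, for every $N$, by a multiple of
$$
\rho^m\int_I\big(T|J_{\Psi(y)}\delta_{1/S}x|\big)^N\,|K^{\Psi(y)}(x)|\,dy.\tag{4.9}
$$
For $Y\in\mathfrak g_j$ with $j<r$, we have $B_\lambda(\delta_{1/S}x,Y)=S^{j-r}B_\lambda(x,Y)$. Lemmata 4.4 and 2.2 then give
$$
\big\|\big(TB_\lambda(\delta_{1/S}x,Y)\big)^NK^\lambda\big\|\lesssim T^{1/2}(T/S)^{N(r-j)}\le T^{1/2-N\varepsilon}.
$$
So this part is negligible too, by (4.9). Integrating over $\mathcal B$ proves the assertion.

**2.** *The integral over $\delta_SU$.*

Let $\ell\in(0,1]$ be the maximum of $|t|$ on $U$, and set
$$
\theta=(\rho T\ell)^{-1}\ge S^{-1}.
$$
If $(x,t)\in U$, then $(x,t/\ell)\in U(\Psi/\rho,\theta)$. Lemma 4.6 and the trivial bound give
$$
|U|\lesssim\ell^m\min(1,\theta)^{R+1}.
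$$
The matrix $\Psi'$ has entries $O(\rho)$. By the choice of $\ell$, at some point of $I$ it has a singular value at most $(T\ell)^{-1}=\rho\theta$. Lemma 4.2(2) therefore implies
$$
\mathcal J_\Psi\lesssim\rho^m\min(1,\theta).
$$
By (4.8) and the Cauchy–Schwarz inequality,
$$
\Big(\int_{\delta_SU}|K_\Psi|\Big)^2\lesssim S^Q(T\theta)^{-m}\min(1,\theta)^{R+2}\le S^QT^{-m}\theta^{\kappa-m}\le T^{m\varepsilon}S^{Q-\kappa}.
$$
The second inequality uses $\kappa\le R+2$. The third uses $\kappa\le m$ and $\theta\ge S^{-1}$. We sum over the remaining cells. As $\varepsilon$ is arbitrary, Theorem 4.1 follows. ∎

## 5. Spectral Multipliers

Let $s_0=d/2$ if $\mathfrak g$ has an abelian subalgebra of codimension one, and let $s_0=(Q-\kappa)/2$ otherwise. Since $\kappa\le m\le Q-d$, in both cases $d/2\le s_0\le(Q-\kappa)/2$.

**Theorem 5.1.** *Let $\mathcal L$ be a sub-Laplacian on a non-abelian stratified group, and let $s>s_0$.*

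1. *If $F$ is supported in $[1/4,4]$ and $0\le\gamma<s-s_0$, then*
$$
\int_G|K_F(g)|(1+|g|_G)^\gamma\,dg\lesssim\|F\|_{L^2_s}.
$$
2. *If $\sup_{\sigma>0}\|F(\sigma\,\cdot)\eta\|_{L^2_s}<\infty$, then $F(\mathcal L)$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for $1<p<\infty$, with norms controlled by this supremum.*

*In particular,*
$$
\varsigma(\mathcal L)\le s_0\le\frac{Q-\min\{m,R+2\}}2\le\frac{Q-1}2 .
$$

*Proof.* **1.** Write $F(\xi)=i\xi e^{-\xi}\hat h(\xi)$, with $\hat h$ supported in $[1/4,4]$. Then $h$ is smooth, and
$$
\big\|(1+|\tau|)^s(|h|+|h'|)\big\|_2\lesssim\|F\|_{L^2_s}.
$$
A smooth dyadic partition gives $h=\sum_{T=2,4,\dots}h_T$, where $h_T\in C_c^\infty((-T,T))$ and $\|h_T\|_2+\|h_T'\|_2\lesssim T^{-s}\|F\|_{L^2_s}$. Since $s>1/2$, the corresponding multipliers sum to $F$ uniformly on $[0,\infty)$.

By Theorems 3.1 and 4.1 and Lemma 2.5(1), every $K\in\mathcal K_T$ satisfies
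$$
\int_G|K(g)|(1+|g|_G)^\gamma\,dg\lessapprox T^{s_0+\gamma}.
$$
Summing over $T$ gives the assertion.

**2.** This follows from 1 by the usual argument [4, 18]. The hypothesis does not depend on the choice of $\eta$. So we may assume that $\eta$ is supported in $[1/4,4]$ and that $\sum_{j\in\mathbb Z}\eta(4^j\xi)=1$ for $\xi>0$. Normalize the supremum to be $1$, and put $F_j=F(4^{-j}\,\cdot)\eta$.

For some $\gamma>0$, the kernels $K_{F_j}$ are bounded in $L^1((1+|g|_G)^\gamma dg)$. Since $K_{F_j}=p_1*K_{e^\xi F_j}$, we also have
$$
\int_G|K_{F_j}(g'g)-K_{F_j}(g)|\,dg\lesssim|g'|_G .
$$
Hence the partial sums of $\sum_j2^{-jQ}K_{F_j}\circ\delta_{2^{-j}}$ satisfy Hörmander's integral condition uniformly. The corresponding operators are uniformly bounded on $L^2$. They converge strongly to $F(\mathcal L)$, because $\mathcal L$ is injective. The Calderón–Zygmund theorem [5] gives the weak type $(1,1)$, and interpolation and duality give the rest. ∎

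Martini, Müller and Nicolussi Golo [17] proved that $\varsigma(\mathcal L)\ge d/2$ on every stratified group. We thus obtain the following sharp results.

**Corollary 5.2.** *We have $\varsigma(\mathcal L)=d/2$, for every sub-Laplacian $\mathcal L$ on $G$, in each of the following cases:*

1. *$G$ has step two and $m\le R+2$; this holds in particular if $G$ has step two and either $m\le4$ or $d\le8$;*
2. *$G$ has any step, and $\mathfrak g$ has an abelian subalgebra of codimension one.*

*Proof.* In step two $Q-m=d$, so $s_0=d/2$ in both cases. In step two we also have $m\le\binom{\dim\mathfrak g_1}{2}$, so $m\ge5$ forces $d\ge9$. ∎

We conclude by returning to the heat kernel, together with two related families of operators.

**Corollary 5.3.** *Let $s>s_0$. Then*
$$
\|p_{1+i\tau}\|_1\lesssim(1+|\tau|)^s\qquad\text{for all }\tau\in\mathbb R.
$$
*Moreover, the wave operator $(1+\mathcal L)^{-s/2}e^{i\sqrt{\mathcal L}}$ and the Bochner–Riesz means $(1-\sigma\mathcal L)_+^{s-1/2}$ are bounded on $L^p(G)$ for $1\le p\le\infty$, the latter uniformly in $\sigma>0$.*

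*Proof.* Fix $s'\in(s_0,s)$, and take $\eta$ as in the last proof of Theorem 5.1. Let $F$ be bounded and continuous on $[0,\infty)$, with $F(0)=1$, and put $\tilde F=F-e^{-\xi}$. Theorem 5.1(1) and homogeneity give
$$
\|K_F\|_1\lesssim1+\sum_{\sigma\in4^{\mathbb Z}}\|\tilde F(\sigma\,\cdot)\eta\|_{L^2_{s'}}.
$$
For $F(\xi)=e^{-(1+i\tau)\xi}$, the terms are $O\big((\sigma|\tau|+(\sigma|\tau|)^{s'})(1+\sigma)^{-N}\big)$ for every $N$. For the wave multiplier they are $O(\min\{\sigma^{1/2},\sigma^{(s'-s)/2}\})$. For $(1-\xi)_+^{s-1/2}$ they are finite, vanish for large $\sigma$, and are $O(\sigma)$ for small $\sigma$. Summation gives the three assertions. ∎
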